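\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{prop}[theorem]{PROPOSITION}
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{definition}[theorem]{DEFINITION}
\newtheorem{assumption}[theorem]{ASSUMPTION}
\newtheorem{example}[theorem]{EXAMPLE}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\bull}{\hfill$\Box$}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\begin{document}

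\title{Fixed-Energy Inverse Scattering and Aharonov-Bohm Effect\\ in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation with electromagnetic potentials outside a compact obstacle in $\R^3$. Ballesteros and Weder showed that the high-velocity limit of the scattering operator determines the fields on planes that miss the obstacle, and those magnetic fluxes, modulo $2\pi$, that are detected by straight lines. We prove that this limit, together with the scattering matrix at one arbitrary positive energy, determines the obstacle, the magnetic field and the electric potential in the whole exterior domain, and all the fluxes modulo $2\pi$. If the potentials are known outside a ball, the scattering matrix at one energy is enough, and the obstacle need not be smooth or convex. The fields need only be measurable and locally bounded, and Coulomb singularities are allowed. The proof carries a continuation method, recently introduced for the smooth anisotropic Calder\'on problem, over to bounded measurable lower-order coefficients. It also gives uniqueness for bounded potentials in the three-dimensional Calder\'on problem with data on an arbitrary boundary patch.
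\end{abstract}

\section{Introduction}

An electron that is kept out of a region can still register the magnetic flux confined there. This is the effect predicted by Aharonov and Bohm \cite{ab} and observed with toroidal magnets by Tonomura et al.\ \cite{to}. It leads to an inverse problem: what do scattering data reveal about the magnets, the fluxes inside them, and the fields around them?

Ballesteros and Weder \cite{bw} considered an obstacle $K\subset\R^3$ whose components are handlebodies, with a magnetic field $B$ and an electric potential $V$ in $\Lambda:=\R^3\setminus K$. From their high-velocity estimates \cite[Theorems 5.7, 5.9]{bw} they drew two conclusions. The scattering operator determines $B$ and $V$ on the union $\Lambda_{\rm rec}$ of the planes contained in $\Lambda$ \cite[Theorem 6.3]{bw}. If $B=0$, it determines modulo $2\pi$ the flux through closed curves built from two lines in $\Lambda$ \cite[Theorem 7.1]{bw}. For connected $K$ the set $\Lambda_{\rm rec}$ is the complement of the convex hull, so it omits even the hole of a single torus. Which fluxes are found depends on the position of the handles.

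We remove both geometric restrictions, and we determine the obstacle as well. In Theorem \ref{main} we prove that, if the potentials are known outside some ball, the scattering matrix at a single energy $E>0$ determines $K$, $V$, and the magnetic potential up to a gauge transformation. Here $K$ is any compact set that is the closure of its interior and has connected complement. In Theorem \ref{main2} we return to the setting of \cite{bw}, where the fields are not known anywhere. The high-velocity limit along distant lines and the scattering matrix at one energy then determine $K$, and $B$ and $V$ in all of $\Lambda$. Theorem \ref{flux} adds the flux modulo $2\pi$ through every closed curve, without assuming $B=0$. These quantities in turn determine the scattering operator, so nothing more can be recovered. Example \ref{example} exhibits a flux that we determine and that does not enter the formulae of \cite{bw}.

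Our theorems are uniqueness statements, and they give neither an inversion formula nor a stability estimate. We also ask somewhat more of $V$ than \cite{bw} does: it has to decay pointwise, and to be locally bounded away from a compact set of zero area.

The plan of the proof comes from the preprints of OpenAI \cite{o1,o2}. They recover a smooth metric, and a smooth unitary connection of rank two, on a compact manifold from zero-frequency measurements on a boundary patch. We take the following ideas from them. The two Green functions are combined in a mixed kernel. The kernel is continued first to a fixed distance from the diagonal and then to shrinking spheres. It transfers solutions of one equation to solutions of the other, and the density of the transfer is estimated by comparing operators that raise and lower the degree of spherical harmonics. Solutions with remote sources make the local identifications single-valued. Earlier forms of some of these tools are in \cite{ze,psu,lls}. The theorems of \cite{o1,o2} have no electric potential, and their proofs use derivatives of the coefficients. Our contribution to the method is a version for lower-order terms that are merely bounded. We derive the equation for the density in a weak form where these terms are never differentiated (Lemma \ref{density}), we prove the coercive estimate in the Sobolev norms that this form allows (Proposition \ref{coercive}), and we conclude by showing that the transfer is a multiplication operator. No result of \cite{o1,o2} is assumed.

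Section 2 contains the assumptions. In Section 3 we pass from the scattering matrix to the Green function. Sections 4 and 5 prove a local continuation theorem. The uniqueness theorems are in Section 6, and the fluxes are treated in Section 7. Appendix A proves the coercive estimate.

For fixed-energy problems without obstacles see \cite{er,we}. With all energies available, the domain and the Hamiltonian were determined in two dimensions in \cite{eio}; see \cite{kkl} for the corresponding boundary spectral problems. The high-velocity method was extended to the Klein-Gordon equation in \cite{bw2}. The earlier results that we know on recovering an obstacle together with an unknown variable medium in three dimensions use an interval of frequencies or a special geometry; see \cite{li,ll} and the account in \cite{llo}. Uhlmann and Wang \cite{uw} recover a potential near the boundary from local boundary data.

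We end with some notation. $B_\rho(x)$ is an open ball and $B_\rho:=B_\rho(0)$. The Sobolev spaces are $\cH^m$. A subscript $s$, as in $L^2_s$ or $\cH^m_s$, indicates the weight $(1+|x|)^s$, and $\mathring\cH^1(\Lambda)$ is the closure of $C_0^\infty(\Lambda)$ in $\cH^1$. We write $\|u\|_X$ for the norm of $L^2(X)$, and $Q^t$ for the bilinear transpose of $Q$. We put $\mathbf p:=-i\nabla$ and use units where $\hbar=1$ and the mass is $1/2$.

\section{The Obstacle, the Potentials and the Hamiltonian}

\begin{assumption}\label{ass}
The configuration $(K,A,V)$ has the following properties.
\begin{enumerate}
\item $K\subset\R^3$ is compact and is the closure of its interior, and $\Lambda:=\R^3\setminus K$ is connected.
\item $A$ is a real, bounded, continuous vector field on $\Lambda$, and $B:=\curl A\in L^\infty_{\rm loc}(\Lambda)$.
\item $V$ is real and square integrable on bounded subsets of $\Lambda$. It is locally bounded on $\Lambda\setminus\Sigma$, where $\Sigma$ is a compact set of zero two-dimensional Hausdorff measure.
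\item For some $\mu>1$ and all large $|x|$, $\ |A|+|\dv A|+|V|\le C|x|^{-\mu}$.
\end{enumerate}
\end{assumption}

Recall that removing a set such as $\Sigma$ does not disconnect a domain of $\R^3$. The Hamiltonian $H=(\mathbf p-A)^2+V$ is the self-adjoint operator of the form $\|(\mathbf p-A)u\|^2+(Vu,u)$ on $\mathring\cH^1(\Lambda)$.

\begin{lemma}\label{gauge}{\bf (Local Coulomb Gauge)}
On every ball $U$ with $\overline U\subset\Lambda$ there is a real $\vartheta\in C^1(U)$ such that $A':=A-\nabla\vartheta$ is bounded and divergence free. Hence, on $U$,
\begin{equation}\label{Q}
H-E=-e^{i\vartheta}Qe^{-i\vartheta},\qquad Q:=\Delta-2iA'\cdot\nabla-|A'|^2-V+E .
\end{equation}
\end{lemma}

\pf Take $\eta\in C_0^\infty(\Lambda)$ equal to one on $U$. The field $\curl(\eta A)$ is bounded and has compact support. So $A':=\curl(-\Delta)^{-1}\curl(\eta A)$ is continuous and divergence free, and $A-A'$ is curl free on $U$. \bull

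By elliptic regularity, if $u\in\cH^1_{\rm loc}$ and $Hu\in L^2_{\rm loc}$, then $e^{-i\vartheta}u\in\cH^2_{\rm loc}$. In particular $u$ is continuous in $\Lambda$. In $\Lambda\setminus\Sigma$ the coefficients of $Q$ and $Q^t$ are locally bounded, so unique continuation from open sets holds there.

\section{Scattering}

This section uses standard stationary arguments. We include them because $K$ is not smooth.

Let $H_0:=-\Delta$ in $L^2(\R^3)$. Let $J$ be a real smooth function, equal to one near infinity and to zero on a ball so large that it contains $K\cup\Sigma$ and that item 4 of Assumption \ref{ass} holds outside it. The wave and scattering operators are
$$
W_\pm:=\mathop{\text{s-lim}}_{t\to\pm\infty}e^{itH}Je^{-itH_0},\qquad S:=W_+^*W_- .
$$
They are unchanged if $J$ is replaced by the characteristic function of $\Lambda$, which is the choice in \cite{bw}. Fix $s$ with $1<2s<\mu$. The first-order operators $T:=HJ-JH_0$ and $T^\dagger:=JH-H_0J$ map $\cH^1_{-s}$ into $L^2_s$. Let $F_0=F_0(E):L^2_s\to L^2(\Sp)$ be the normalized trace of the Fourier transform on the sphere of radius $\sqrt E$. We use two classical facts.

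\noindent (a) \cite{ag} For every $s>1/2$ the free resolvent has norm-continuous boundary values $R_0^\pm=(H_0-E\mp i0)^{-1}:L^2_s\to\cH^2_{-s}$, and $R_0^+-R_0^-=2\pi iF_0^*F_0$. If $h\in L^2_s$ and $F_0h=0$, then $R_0^\pm h\in\cH^2_{s-1}$.

\noindent (b) \cite[Theorem 17.2.8]{h3} Suppose that outside a ball $|(\Delta+E)u|\le C|x|^{-1}(|u|+|\nabla u|)$ and $u\in\cH^1_s$ for all $s$. Then $u=0$ there.

\begin{lemma}\label{rellich}
Let $h\in L^2_s$ and $F_0h=0$. If $u=R_0^\pm h$ solves $(H-E)u=0$ for large $|x|$, then $u=0$ for large $|x|$.
\end{lemma}

\pf For large $|x|$ we have $h=(H_0-H)u$. By (a), $u\in\cH^2_{s-1}$, so $h\in L^2_{s+\mu-1}$. We iterate and apply (b). \bull

\begin{prop}\label{lap}
For $E>0$ and $f\in L^2_s$ the limits $R^\pm f:=(H-E\mp i0)^{-1}f$ exist in $L^2_{-s}$ and are continuous in $E$. The operators $R^\pm:L^2_s\to\cH^1_{-s}$ are bounded, $\chi R^\pm f\in\mathring\cH^1(\Lambda)$ for $\chi\in C_0^\infty(\R^3)$, and
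\begin{equation}\label{res}
JR^\pm=R_0^\pm(J-T^\dagger R^\pm).
\end{equation}
\end{prop}

\pf We treat the upper sign. Let $z_n\to E$ with ${\rm Im}\,z_n>0$, let $f_n\to f$ in $L^2_s$, and suppose that $u_n:=(H-z_n)^{-1}f_n$ is bounded in $L^2_{-s}$. Testing the equation with $(1+|x|)^{-2s}u_n$ bounds $u_n$ in $\cH^1_{-s}$. Since $Ju_n=(H_0-z_n)^{-1}(Jf_n-T^\dagger u_n)$, the sequence is also bounded in $\cH^1_{-s'}$ for $1/2<s'<s$. Extending by zero to $K$ and using Rellich's theorem, we find a subsequence that converges in $L^2_{-s}$. Its limit $u$ satisfies the Dirichlet condition, $(H-E)u=f$, and $Ju=R_0^+(Jf-T^\dagger u)$.

Suppose that $u\in\cH^1_{-s}$ has these three properties with $f=0$, and put $h:=-T^\dagger u=(H_0-E)Ju$. The current ${\rm Im}(\bar u\nabla u)-A|u|^2$ has zero flux through large spheres, and $|A||u|^2$ is integrable. Green's formula then gives ${\rm Im}(h,Ju)=0$, that is, $F_0h=0$. By Lemma \ref{rellich} and unique continuation, $u=0$.

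Applied to normalized sequences, this shows that $(H-z_n)^{-1}:L^2_s\to L^2_{-s}$ is uniformly bounded. It also shows that all subsequential limits coincide. \bull

The operator $S$ is the direct integral of the scattering matrices, which are given by the stationary formula \cite{ya}
\begin{equation}\label{S}
S(E)=I-2\pi i\,F_0\,(JT-T^\dagger R^+T)\,F_0^* .
\end{equation}
The right side is weakly continuous in $E$, and this specifies $S(E)$ for every $E>0$. When we compare two configurations we label all objects by $j=1,2$.

\begin{prop}\label{green}
Suppose that $K_j\cup\Sigma_j\subset B_{\rho_*}$, that $A_1=A_2$ and $V_1=V_2$ in $\Omega_\infty:=\{|x|>\rho_*\}$, and that $S_1(E)=S_2(E)$. Then $R_1^+f=R_2^+f$ in $\Omega_\infty$ for all $f\in C_0^\infty(\Omega_\infty)$.
\end{prop}

\pf Take the same $J$, supported in $\Omega_\infty$, for both configurations. Then $T$ and $T^\dagger$ are the same too. For $g\in L^2(\Sp)$ the function $u:=(R_1^+-R_2^+)TF_0^*g$ solves the homogeneous equation in $\Omega_\infty$. By (\ref{res}), $Ju=-R_0^+T^\dagger u$, and by (\ref{S}), $F_0T^\dagger u=0$. Lemma \ref{rellich} and unique continuation give $u=0$ in $\Omega_\infty$.

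Taking adjoints, $F_0T^\dagger(R_1^--R_2^-)f=0$ for $f\in C_0^\infty(\Omega_\infty)$. The same argument shows that $(R_1^--R_2^-)f=0$ in $\Omega_\infty$. We take adjoints once more. \bull

For $x\in\Lambda$ the functional $f\mapsto (R^+f)(x)$ is bounded on $L^2_s$, locally uniformly in $x$. Its kernel is the Green function $G(x,\cdot)\in L^2_{-s}$. For $\phi\in D(H)$ with compact support,
\begin{equation}\label{delta}
\int G(x,y)\,(H-E)\phi(y)\,dy=\phi(x).
\end{equation}
Away from the diagonal and from $\Sigma$, the function $G$ solves the equation $(H-E)u=0$ in $x$ and its transpose in $y$.

\section{Continuation of Kernels}

We call $Q=\Delta+b\cdot\nabla+q$ \emph{admissible} if $\beta(Q):=\|b\|_\infty+\|\dv b\|_\infty+\|q\|_\infty<\infty$. The coefficients may be complex. Then $Q^t$ is admissible too, and $L^2_{\rm loc}$ solutions of $Qu=0$ belong to $W^{2,p}_{\rm loc}$ for all $p<\infty$.

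Given admissible $Q_1,Q_2$, a \emph{bisolution} is an $L^2_{\rm loc}$ function $\Gamma(x,y)$ on an open subset of $\R^3\times\R^3$ that is annihilated by $Q_1$ in $x$ and by $Q_2^t$ in $y$. Arguing in each variable on small products of balls, we see that bisolutions are continuous and have the unique continuation property on connected open sets.

This section and the next prove the following theorem.

\begin{theorem}\label{local}{\bf (Local Continuation)}
Let $U$ be a ball with center $x_0$, and let $O\subset U$ be a ball with $x_0\in\partial O$. Let $Q_1,Q_2$ be admissible in $U$, and let $\Gamma$ be a bisolution on $\big((O\times U)\cup(U\times O)\big)\setminus\{x=y\}$. Suppose that, for some $c\in C^1(O)$,
\begin{equation}\label{pole}
\Gamma(x,\cdot)\in L^2_{\rm loc}(U),\qquad Q_2^t\,\Gamma(x,\cdot)=c(x)\,\delta_x,\qquad x\in O .
\end{equation}
Then there are a connected open neighborhood $U'$ of $x_0$ and $\tilde c\in C^1(U')\cap\cH^2(U')$ such that $Q_1(\tilde cv)=\tilde c\,Q_2v$ for all $v\in\cH^2_{\rm loc}(U')$, and $\tilde c=c$ on a nonempty open subset of $O\cap U'$.
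\end{theorem}

\subsection{Extension from a Cross}

\begin{definition}
A triple of bounded open sets $X_0\subset X'\subset X_1$ has exponent $\theta\in(0,1)$ if, for each admissible $Q$, there is a $C$ such that all solutions in $L^2(X_1)$ satisfy
$\|u\|_{X'}\le C\|u\|_{X_0}^\theta\|u\|_{X_1}^{1-\theta}$.
\end{definition}

By H\"older's inequality the same estimate then holds for solutions with values in a Hilbert space.

We call a smooth real function $\varphi$ a \emph{weight} at $x$ if $\nabla\varphi(x)\ne0$ and the Hessian $\varphi''(x)$ has positive trace on every plane that contains $\nabla\varphi(x)$. This is H\"ormander's condition for the Laplacian. If it holds on a compact set, then for $u\in\cH^2$ supported near that set and large $\tau$ \cite[Theorem 8.3.1]{h1},
\begin{equation}\label{carl}
\tau^3\|e^{\tau\varphi}u\|^2+\tau\|e^{\tau\varphi}\nabla u\|^2\le C\|e^{\tau\varphi}\Delta u\|^2 .
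\end{equation}
For large $\tau$ we may replace $\Delta$ here by any admissible $Q$.

\begin{lemma}\label{small}
Let $X_0\subset X_1$ and $D$ be bounded open sets with $\overline D\subset X_1$, let $\varphi$ be a weight on $\overline D$, and let $m<l<M$. Suppose that $\varphi<M$ on $\partial D$ and $\varphi<m$ on $\partial D\setminus X_0$. Put $X':=X_0\cup\{x\in D:\varphi>l\}$. Then $(X_0,X',X_1)$ has exponent $(l-m)/(M-m)$.
\end{lemma}

\pf Apply (\ref{carl}) to $\chi u$, where $\chi=1$ on $\overline D$ and $\chi$ is supported close to $\overline D$. With interior estimates for $\nabla u$ this gives
$$
\|u\|_{D\cap\{\varphi>l\}}\le C\big(e^{\tau(M-l)}\|u\|_{X_0}+e^{-\tau(l-m)}\|u\|_{X_1}\big)
$$
for large $\tau$, and hence, with a larger $C$, for all $\tau\ge0$. We optimize in $\tau$. \bull

A function $F(\log|x|)$ is a weight where $F'\neq0$ and $F''>0$. Taking $F(t)=\mp t+\eta t^2$ with $\eta>0$ small, we obtain for $\rho_0<\rho<\rho_1<\rho_2$:
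\begin{align}
&(B_{\rho_0},B_\rho,B_{\rho_1})\ \text{has every exponent below}\ \frac{\log(\rho_1/\rho)}{\log(\rho_1/\rho_0)},\label{balls}\\
&(B_{\rho_2}\setminus\overline B_{\rho_1},\,B_{\rho_2}\setminus\overline B_{\rho},\,B_{\rho_2}\setminus\overline B_{\rho_0})\ \text{has every exponent below}\ \frac{\log(\rho/\rho_0)}{\log(\rho_1/\rho_0)}.\label{shells}
\end{align}
By chains of balls, a triple has some exponent whenever $X_0\neq\emptyset$, $\overline{X'}\subset X_1$ and $X_1$ is connected.

The next lemma is a form of the common basis method \cite{ze,o1}.

\begin{lemma}\label{cross}
Let $(X_0,X',X_1)$ and $(Y_0,Y',Y_1)$ have exponents $\theta$ and $\theta'$, with $\theta+\theta'>1$. Let $\Gamma$ be a square integrable bisolution on $(X_0\times Y_1)\cup(X_1\times Y_0)$. Then there is a bisolution on $X'\times Y'$ that equals $\Gamma$ on $X_0\times Y'$.
\end{lemma}

\pf Let $\mathcal S\subset L^2(Y_1)$ be the closed space of solutions of $Q_2^tu=0$, and let $P:\mathcal S\to L^2(Y_0)$ be restriction. For $n\ge0$ let $\Pi_n$ be the spectral projection of $P^*P$ for $(4^{-n-1},4^{-n}]$. Define
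$$
\Gamma_n(x):=(P^*P)^{-1}\Pi_nP^*\big(\Gamma(x,\cdot)|_{Y_0}\big),\qquad x\in X_1 .
$$
This is an $\mathcal S$-valued solution of $Q_1\Gamma_n=0$, and its norm in $L^2(X_1;\mathcal S)$ is $O(2^n)$. On $X_0$ it equals $\Pi_n\Gamma(x,\cdot)$, so its norm there is $O(1)$. Hence its norm in $L^2(X';\mathcal S)$ is $O(2^{n(1-\theta)})$. On the range of $\Pi_n$ we have $\|u\|_{Y'}\le C2^{-n\theta'}\|u\|_{Y_1}$. Therefore $\sum\Gamma_n$ converges in $L^2(X'\times Y')$. For $x\in X_0$ the sum differs from $\Gamma(x,\cdot)$ by an element of $\ker P$, and such an element vanishes on $Y'$. \bull

\subsection{Continuation I. A Fixed Distance from the Diagonal}

After shrinking $U$ and $O$ and applying a similarity, we may assume that $x_0=0$, $U=B_4$ and $O=B_1(e_1)$, where $e_1=(1,0,0)$.

\begin{lemma}\label{fixed}
Let $\delta'>0$. For all small $d>0$ there is a bisolution on
$$\{(x,y)\in B_{3d}\times B_{3d}:\ x\ne y,\ \text{and}\ x\in O\ \text{or}\ |x-y|>\delta'd\}$$
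that equals $\Gamma$ for $x\in O$.
\end{lemma}

\pf Step 1. The triple $Y_0=B_{1/4}(3e_1/2)$, $Y'=\{1<|y|<3\}$, $Y_1=\{1/2<|y|<7/2\}$ has some exponent. The balls with center $e_1/20$ and radii $1/20-\sigma$, $1/20+\sigma$, $1/5$ have exponents that tend to $1$ as $\sigma\to0$. So Lemma \ref{cross} gives, for some $\sigma>0$, a bisolution $\Gamma'$ on $B_\sigma\times\{1<|y|<3\}$. By unique continuation in $x$, it equals $\Gamma$ for $x\in O$.

Step 2. Let $p\in\R^3$ with $p_1\ge1$, and let $0<t<t'$. Choose $0<\rho_0<\rho_0'<\min(t,1/2)$ with $t'/\rho_0'>t/\rho_0$. As $(X_0,X',X_1)$ take the balls with center $dp$ and radii $d\rho_0$, $dt$, $\sigma/2$. As $(Y_0,Y',Y_1)$ take the shells with center $dp$, outer radius $5/2$, and inner radii $2$, $dt'$, $d\rho_0'$. For small $d$ we have $\overline X_0\subset O$, so we can use $\Gamma$ on $X_0\times Y_1$ and $\Gamma'$ on $X_1\times Y_0$. By (\ref{balls}) and (\ref{shells}), the sum of the exponents can be taken arbitrarily close to
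$$
1-\frac{\log(t/\rho_0)}{\log\big(\sigma/(2d\rho_0)\big)}+\frac{\log(t'/\rho_0')}{\log\big(2/(d\rho_0')\big)} .
$$
This exceeds $1$ for small $d$, and we obtain a bisolution on $X'\times Y'$. By unique continuation in $x$, on the convex sets $X'\cap O$ and $X'$, it equals $\Gamma$ whenever $x\in O$ or $y\in O$. Steps 1 and 2 also apply with $x$ and $y$ interchanged.

Step 3. Magnify by $1/d$. For any fixed $L$ and small $d$, we now have extensions to the product $B_t(p)\times(B_L\setminus\overline{B_{t'}(p)})$ and to the product with the factors reversed. If $x\ne y$, there is a $p$ with $p_1\geq1$ and $|x-p|\ne|y-p|$. Hence finitely many such products cover $\{(x,y)\in\overline B_3\times\overline B_3:|x-y|\ge\delta'\}$. Take $L>3$ so large that $B_L$ contains all the balls involved. Then take $d$ so small that the magnified $O$ contains $B_L\cap\{x_1\ge1\}$.

It remains to check that the extensions agree. If two balls with centers $p,q$ intersect, their intersection is convex and meets the segment $[p,q]\subset O$. This handles two products of the same kind. Two products of opposite kinds intersect in a connected set
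$$\big(B_t(p)\setminus\overline{B_{u'}(q)}\big)\times\big(B_u(q)\setminus\overline{B_{t'}(p)}\big).$$
Suppose that this set is not empty and, by symmetry, that $p_1\ge q_1$. Then the first factor meets the ray that starts at $p$ and points away from $q$ (we use the direction $e_1$ if $p=q$). This ray lies in $\{x_1\ge1\}$. So both extensions equal $\Gamma$ on an open part of the intersection, and they agree on all of it. \bull

Let $\kappa$ be a M\"obius map and put $j:=|\det\kappa'|^{1/6}$. The rule $\tilde Q(j\,u\circ\kappa)=j^5(Qu)\circ\kappa$ preserves $\Delta$, commutes with transposition, and so preserves admissibility away from the pole of $\kappa$. The kernel $j(x)\Gamma(\kappa x,\kappa y)j(y)$ is a bisolution for the new operators, and it satisfies (\ref{pole}) with $c\circ\kappa$. The conclusion of Theorem \ref{local} is invariant as well.

We apply this to the magnification by $1/d$, which multiplies $\beta(Q_j)$ by at most $d$, and then to the inversion in $\partial B_1(e_1)$. The inversion fixes $0$ and maps $\overline B_{1/2}$ into $B_3$. By Lemma \ref{fixed}, it is enough to prove Theorem \ref{local} in the following situation, which we assume from now on:
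$$
U=B_{1/2},\qquad Z:=\overline{B_1(e_1)}=\{|x|^2\le2x_1\},\qquad O=U\setminus Z .
$$
The kernel $\Gamma$ satisfies (\ref{pole}) and is a bisolution on
$$
\Omega_*:=\{(x,y)\in U\times U:\ x\ne y,\ \text{and}\ x\in O\ \text{or}\ |x-y|>\delta'\},
$$
and $\beta(Q_j)\le\beta$. The positive numbers $\delta'$ and $\beta$ are as small as we wish.

\subsection{Continuation II. Shrinking Spheres}

Put $a:=1/100$. For $0<\ep\le1$ and $x\in U$ define
$$
h_\ep(t):=\ep\log(1+e^{t/\ep}),\qquad r_\ep(x):=\delta\,h_\ep(x_1-a)^3e^{-|x|^2}.
$$
We write $r=r_\ep=e^{-w}$, $\gamma:=\nabla w$ and $\lambda:=1/h_\ep(x_1-a)\ge1$. The function $h_\ep$ increases strictly with $\ep$, and $h_\ep(t)\ge t$. It is log-concave, because $\log(1+e^t)\le e^t$. By scaling, $|h_\ep^{(n)}|\le C_nh_\ep^{1-n}$ for $n\ge1$. Therefore
\begin{equation}\label{r}
w''\ge2I,\qquad|\partial^\alpha w|\le C_\alpha\lambda^{|\alpha|}\quad(|\alpha|\ge1),\qquad r\lambda^3\le\delta,
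\end{equation}
with absolute constants $C_\alpha$. The number $\delta$ is a small absolute constant, fixed by Lemma \ref{geom} and Proposition \ref{coercive}. We also require that $r<1/10$ and $|\nabla r|\le1/2$. We then take $\delta':=\delta a^3/4$, so that
\begin{equation}\label{deep}
r_\ep(x)>2\delta'\quad\text{if}\ x_1\ge2a\ \text{or}\ \ep=1 .
\end{equation}

\begin{lemma}\label{geom}
Let $\delta$ be small, and let $\bar y=\bar x+r(\bar x)\nu$ with $\bar x\in U$ and $|\nu|=1$. There are weights $\varphi$ at $\bar x$ and $\psi$ at $\bar y$, with $\varphi(\bar x)=\psi(\bar y)=0$, such that near $(\bar x,\bar y)$
$$
|x-y|\le r(x)\quad\Longrightarrow\quad\varphi(x)+\psi(y)\le0 .
$$
\end{lemma}

\pf Here $r,\gamma,w'',\lambda$ denote the values at $\bar x$. Put $n:=\nu-r\gamma$ and $m(u):=(\nu\cdot u)\gamma-(\gamma\cdot\nu)u$. Define the quadratic forms
$$
P_0(u):=2(\gamma\cdot u)(\nu\cdot u)-(\gamma\cdot\nu)|u|^2,\qquad P_1(u):=|m(u)|^2-(\gamma\cdot u)^2,\qquad P(u):=P_0(u)+rP_1(u)-r|u|^2,
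$$
and the functions
$$
\psi(\bar y+u):=\nu\cdot u+\tfrac12P_0(u)+\tfrac r4|u|^2,\qquad\varphi(\bar x+u):=-n\cdot u-\tfrac12P(u).
$$

We first check that these are weights. On the plane with unit normal $e$ the trace of $P_0$ is $-2(\gamma\cdot e)(\nu\cdot e)$. If $e\perp\nu$ it vanishes, so $\psi$ is a weight. If $e\perp n$, then $\nu\cdot e=r\gamma\cdot e$. Moreover, $\tr P_1=(\gamma\cdot\nu)^2$ and $P_1(e)=(\gamma\cdot\nu)^2-(\gamma\cdot e)^2+O(r\lambda^3)$. So the trace of $P$ on $e^\perp$ is
$$-r(\gamma\cdot e)^2-2r+O(\delta r)<0,$$
and $\varphi$ is a weight.

Since $\psi$ increases in the direction $\nu$, it suffices to prove the inequality on the hypersurface $|x-y|=r(x)$. Write $x=\bar x+u$ and $y=\bar y+u+z+\zeta\nu$ with $z\perp\nu$. Up to terms of third order in $(u,z)$, the hypersurface is
$$
\zeta=-r\gamma\cdot u+\frac r2\big((\gamma\cdot u)^2-w''(u,u)\big)-\frac{|z|^2}{2r}.
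$$
The bilinear form of $P_0$ satisfies $P_0(u,\nu)=\gamma\cdot u$ and $P_0(u,z)=m(u)\cdot z$. Substituting, and again omitting terms of third order, we obtain
$$
\varphi(x)+\psi(y)=-\frac r2w''(u,u)+\frac{3r}4|u|^2-\frac{|z-rm(u)|^2}{2r}+O\big(r^2\lambda^3|u|^2+\lambda|z|^2\big),
$$
with an absolute constant in the last term. By (\ref{r}), the first two terms add up to at most $-r|u|^2/4$, and the last is at most $C\delta\,(r|u|^2+|z-rm(u)|^2/r)$. For small $\delta$ the quadratic part is thus negative definite. \bull

\begin{prop}\label{tubes}
For every $\ep\in(0,1]$, $\Gamma$ extends to a bisolution on
$$\Omega_\ep:=\Omega_*\cup\{(x,y)\in U\times U:|x-y|>r_\ep(x)\}.$$
\end{prop}

\pf For fixed $x$ the slices of $\Omega_\ep$ are connected, so an extension is unique. By (\ref{deep}), $\Omega_1=\Omega_*$. Suppose that the infimum $\ep_0$ of the $\ep$ for which an extension exists is positive. By monotonicity $\Gamma$ extends to $\Omega_{\ep_0}$. Put $r=r_{\ep_0}$. By (\ref{deep}), the set
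$$\mathcal C:=\{(x,y):x\in Z\cap U,\ |x-y|=r(x)\le\delta'\}$$
is compact in $U\times U$.

Let $(\bar x,\bar y)\in\mathcal C$, and take $\varphi,\psi$ from Lemma \ref{geom}. For small $\eta,\rho>0$ the function $\tilde\varphi:=\varphi-\eta|x-\bar x|^2$ is a weight on $\overline{B_{2\rho}(\bar x)}$, and $\tilde\varphi\le\varphi-\eta'\varphi^2$ there for some $\eta'>0$. For small $s>0$ put
$$
X_0:=B_{2\rho}(\bar x)\cap\{\varphi>s+s^3\},\quad X_1:=B_{2\rho}(\bar x)\cap\{\varphi>-s+s^3\},\quad D:=B_\rho(\bar x)\cap\{|\varphi-2s^3|<s\}.
$$
Lemma \ref{small} applies to $\tilde\varphi$ with $M=s-\eta's^2/2$, $m=-s-\eta's^2/2$ and $l=-\eta's^2/4$. Indeed, on the spherical part of $\partial D$ we have $\tilde\varphi\le2s-\eta\rho^2<m$, and on the two level surfaces we use $\tilde\varphi\le\varphi-\eta'\varphi^2$. We obtain a triple $(X_0,X',X_1)$ with exponent $1/2+\eta's/8$. The set $X'$ contains the segment of length $\rho$ that leaves $\bar x$ in the direction $\nabla\varphi(\bar x)$. On this segment $\varphi\ge0$, and it ends in $X_0$.

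Construct $(Y_0,Y',Y_1)$ from $\psi$ in the same way, with the same $s$. On the closure of $(X_0\times Y_1)\cup(X_1\times Y_0)$ we have $\varphi+\psi\ge2s^3$, so $\Gamma$ is defined and bounded there. Lemma \ref{cross} gives a bisolution on the neighborhood $X'\times Y'$ of $(\bar x,\bar y)$. By unique continuation along the segment, it equals $\Gamma$ near $(\bar x,y)$ for every $y\in Y'$ with $\psi(y)>0$.

Use the coordinates $(x,\omega,t)$ defined by $y=x+(r(x)+t)\omega$, $\omega\in\Sp$. We have shown that each point of $\mathcal C$ has a neighborhood $\mathcal N\times(-t_0,t_0)$, with $\mathcal N$ connected, that carries a bisolution equal to $\Gamma$ for $t>0$. Consider the overlap of two such neighborhoods, or of one of them with $\Omega_{\ep_0}$. From any point of the overlap we can increase $t$ until it is positive without leaving the overlap. So the extensions agree. Finally, the union of $\Omega_{\ep_0}$ and a neighborhood of $\mathcal C$ contains $\Omega_\ep$ for some $\ep<\ep_0$, by (\ref{deep}) and compactness. This is a contradiction. \bull

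\section{Estimates on Shrinking Spheres}

Proposition \ref{tubes} gives no bound as $\ep\to0$. We now obtain one.

Let $N$ be the operator on $L^2(\Sp)$ that multiplies spherical harmonics of degree $k$ by $k$. In this section $\cH^s=\cH^s(\Sp)$, with norm $\|g\|_s:=\|(2N+1)^sg\|_{L^2}$, and $\la\cdot,\cdot\ra$ is the bilinear pairing on $\Sp$. We denote by $D_jg$ the trace of the $j$th derivative of the harmonic extension of $g$. We put
\begin{equation}\label{L}
\cA_j^0:=r^{-1}D_j-\gamma_jN,\qquad L:=\sum_{j=1}^3\big(\partial_{x_j}+(\cA_j^0)^t\big)^2 .
\end{equation}
The following estimate is proved in Appendix A.

\begin{prop}\label{coercive}
Let $\delta$ be small. Let $u\in L^2(U;\cH^{1/2})$ have compact support in $U$, with $\nabla u\in L^2(U;\cH^{-1/2})$ and $Lu\in L^2(U;\cH^{-1})$. Then, with an absolute constant,
$$
\int\big(\|u\|_{1/2}^2+\|r\nabla u\|_{-1/2}^2\big)\,\frac{dx}r\le C\int\|rLu\|_{-1}^2\,\frac{dx}r .
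$$
\end{prop}

\subsection{The Transfer and its Density}

Let $x\in B_{2/5}$ and $r=r_\ep$, and let $v$ solve $Q_2v=0$ in $B_{r(x)}(x)$. Take $\eta\in C_0^\infty(B_{r(x)}(x))$ equal to one near the closed concentric ball of radius $r_{\ep/2}(x)$, and define
$$
\cT v(x):=\int\Gamma(x,y)\,Q_2(\eta v)(y)\,dy .
$$
Since $Q_2^t\Gamma=0$, the integral is the same for every cutoff that is supported in the domain of $v$ and equals one near the set where $\Gamma(x,\cdot)$ is not defined. In particular, for solutions in $U$ it does not depend on $\ep$. Locally in $x$ one $\eta$ can be used. Together with (\ref{pole}), this gives
\begin{equation}\label{T}
Q_1\cT v=0,\qquad\cT v=cv\ \text{in}\ O .
\end{equation}

The rescaled function $\tilde v(z):=v(x+r(x)z)$ solves $\Delta\tilde v=-rb_2\cdot\nabla\tilde v-r^2q_2\tilde v$ in the unit ball. For small $\beta$ the Dirichlet problem $\tilde v|_{\Sp}=g\in\cH^{1/2}$ is uniquely solvable, and $\tilde v$ differs from the harmonic extension of $g$ by $O(\beta r\|g\|_{1/2})$ in $\cH^2(B_1)$. Hence the radial derivative on $\Sp$ is
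\begin{equation}\label{DN}
\partial_\rho\tilde v=Ng+\cR_xg,\qquad\|\cR_xg\|_{1/2}\le C\beta r\|g\|_{1/2},
\end{equation}
where $\cR_x$ is strongly continuous in $x$. We write $g_v(x)$ for the function $\omega\mapsto v(x+r(x)\omega)$.

\begin{lemma}\label{density}
There is a function $f=f_\ep$ on $B_{2/5}$, locally bounded in $\cH^{1/2}$ and locally Lipschitz in $\cH^{-1/2}$, such that $\cT v(x)=\la f(x),g_v(x)\ra$ for all $\cH^1$ solutions $v$ in $B_{r(x)}(x)$. For almost every $x$,
\begin{equation}\label{Lf}
\|rLf\|_{-1}\le C\beta\big(\|f\|_{1/2}+\|r\nabla f\|_{-1/2}\big),
\end{equation}
with an absolute constant.
\end{lemma}

\pf Constants denoted by $C_\ep$ may depend on $\ep$ and $\Gamma$, and are locally uniform in $x$.

Step 1. Since $Q_2(\eta v)=[Q_2,\eta]v$, an integration by parts gives $\cT v(x)=\int Fv$ with $\|F\|_{L^2}\le C_\ep$. Solve $Q_2^tu=F$ in $B_{r(x)}(x)$ with $u\in\cH^2\cap\mathring\cH^1$. By Green's formula, $f(x):=r^2\partial_nu$ represents $\cT$, and $\|f(x)\|_{1/2}\le C_\ep$.

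Let $t$ be small, let $g\in C^\infty(\Sp)$, and let $v$ be the solution in $B_{r(x)+3t}(x)$ with boundary values $g$. For $|x'-x|\le t$, interpolate linearly between the boundary of this ball and $\partial B_{r(x')}(x')$. On the intermediate spheres the trace of $\nabla v$ is bounded in $\cH^{s-1}$ by $C_\ep\|g\|_s$, for $s=1/2$ and $s=3/2$. For $s=1/2$ this uses $\Delta v\in L^2$. Integrating along the interpolation,
\begin{equation}\label{approx}
\|g_v(x')-g\|_{s-1}\le C_\ep t\|g\|_s\quad(s=\tfrac12,\tfrac32),\qquad\|g_v(x')\|_{3/2}+\|\nabla g_v(x')\|_{1/2}\le C_\ep\|g\|_{3/2}.
\end{equation}
Also, $|\cT v(x)-\cT v(x')|\le C_\ep t\|g\|_{1/2}$. Since $f$ is bounded in $\cH^{1/2}$, it follows that $|\la f(x)-f(x'),g\ra|\le C_\ep t\|g\|_{1/2}$. This is the Lipschitz property.

Step 2. For any smooth $v$ the chain rule gives, on $|z|=1$,
\begin{gather*}
\partial_jg_v=r^{-1}\partial_j\tilde v-\gamma_j\partial_\rho\tilde v,\\
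\Delta_xg_v=r^{-2}\big(\Delta\tilde v+2\nabla r\cdot\tilde v''\omega+|\nabla r|^2\partial_\rho^2\tilde v\big)+r^{-1}(\Delta r)\,\partial_\rho\tilde v .
\end{gather*}
In terms of the gradient and the Laplacian of the sphere,
$$
\nabla\tilde v=\omega\,\partial_\rho\tilde v+\nabla_Sg_v,\qquad\tilde v''\omega=\omega\,\partial_\rho^2\tilde v+\nabla_S(\partial_\rho\tilde v-g_v),\qquad\partial_\rho^2\tilde v=\Delta\tilde v-2\partial_\rho\tilde v-\Delta_Sg_v .
$$
So $\partial_jg_v$ and $\Delta_xg_v$ are expressed through $g_v$, $\partial_\rho\tilde v$ and $\Delta\tilde v$. These expressions extend to $v\in\cH^2$ as identities in $L^2_{\rm loc}(dx;\cH^{-1/2})$, because the maps $x\mapsto x+r(x)\omega$ are uniformly bi-Lipschitz. If $Q_2v=0$, we substitute (\ref{DN}) and the equation for $\tilde v$, and we obtain
$$
\partial_jg_v=\cA_jg_v,\qquad\Delta_xg_v=\cB g_v,
$$
with operators that depend on $x$ but not on $v$. For $Q_2=\Delta$ these operators are $\cA_j^0$ and $\cB^0:=\sum_j\big((\partial_j\cA_j^0)+(\cA_j^0)^2\big)$. The additional terms contain $\cR_xg$, $\nabla_S\cR_xg$, or the trace of $\Delta\tilde v$, whose $L^2$ norm is at most $C\beta r\|g\|_1$. Since $\nabla r$ and $\Delta r$ are bounded,
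\begin{equation}\label{pert}
\|(\cA_j-\cA_j^0)g\|_{1/2}\le C\beta\|g\|_{1/2},\qquad\|r(\cB-\cB^0)g\|_{-1/2}\le C\beta\|g\|_1 .
\end{equation}

Step 3. For compactly supported $g\in L^2(dx;\cH^{3/2})$ with $\nabla g\in L^2(dx;\cH^{1/2})$ define
$$
I(g):=\int\Big[\sum_j\la\partial_jf,\,2\cA_jg-\partial_jg\ra+\la f,\cB g\ra+\sum_jb_{1,j}\big(\la\partial_jf,g\ra+\la f,\cA_jg\ra\big)+q_1\la f,g\ra\Big]dx .
$$
For a fixed compact support this functional is continuous in these norms. We have $\dv\la f,\nabla g_v\ra=\sum_j\la\partial_jf,\cA_jg_v\ra+\la f,\cB g_v\ra$, as one sees by first projecting $f$ onto finitely many degrees. Hence, by (\ref{T}),
$$I(\zeta g_v)=\int\zeta\,Q_1\cT v\,dx=0$$
whenever $\zeta\in C_0^\infty$ and $v$ is a solution near all the closed balls $\overline{B_{r(x)}(x)}$, $x\in\supp\zeta$.

Now let $g(x,\omega)$ be smooth with compact support. Take a partition of unity $\zeta_i\in C_0^\infty(B_t(x^i))$ with bounded overlap and $|\nabla\zeta_i|\le C/t$. Let $v_i$ be the solution in $B_{r(x^i)+3t}(x^i)$ with boundary values $g(x^i)$, and put $g^t:=\sum\zeta_ig_{v_i}$. By (\ref{approx}), as $t\to0$, $g^t$ tends to $g$ uniformly in $\cH^{1/2}$ and stays bounded in $\cH^{3/2}$. Moreover,
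$$\nabla g^t=\sum\nabla\zeta_i\,(g_{v_i}-g)+\sum\zeta_i\nabla g_{v_i}$$
stays bounded in $\cH^{1/2}$. So $g^t\to g$ weakly, and $I(g)=\lim I(g^t)=0$. This means that, as distributions,
$$
\Delta f+2\sum_j\cA_j^t\partial_jf+\cB^tf+\sum_jb_{1,j}(\partial_j+\cA_j^t)f+q_1f=0 .
$$
With $\cA^0_j,\cB^0$ in place of $\cA_j,\cB$, the first three terms are $Lf$. So (\ref{Lf}) follows from (\ref{pert}). \bull

\subsection{Proof of Theorem \ref{local}}

Let $U':=B_{a/8}$. Fix $\chi\in C_0^\infty(B_{1/3}\cap\{x_1>-a/4\})$ equal to one near $\overline{U'}\cup(Z\cap\{x_1\le2a\})$. We claim that, almost everywhere on $\supp\nabla\chi$ and uniformly in $\ep$,
\begin{equation}\label{edge}
\|f\|_{-1/2}+\sum_j\|r(\partial_j+\cA_j^t)f\|_{-1/2}\le C .
\end{equation}
At a point where $f$ is differentiable we have $\partial_j\cT v=\la(\partial_j+\cA_j^t)f,g_v\ra$ for solutions $v$ in slightly larger balls. The traces of such solutions are dense in $\cH^{1/2}$, by (\ref{approx}). So it suffices to show that $|\cT v(x)|+r|\nabla\cT v(x)|\le C\|g_v(x)\|_{1/2}$. The part of $\supp\nabla\chi$ where $x_1\le2a$ is a compact subset of $O$. There $\cT v=cv$, and we use the interior estimates for $\tilde v$. Where $x_1\ge2a$ we have $r>2\delta'$, so $\cT v$ can be computed from the kernel on $\Omega_*$ with a cutoff independent of $\ep$. This proves (\ref{edge}).

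Put $u:=\chi f$. Then $Lu=\chi Lf+2\sum_j\partial_j\chi\,(\partial_j+(\cA_j^0)^t)f+(\Delta\chi)f$. By (\ref{Lf}), (\ref{pert}) and (\ref{edge}),
$$
\|rLu\|_{-1}\le C\beta\big(\|u\|_{1/2}+\|r\nabla u\|_{-1/2}\big)+C',
$$
where $C$ is absolute and $C'$ is independent of $\ep$. We fix $\beta$ so small that the first term is absorbed in Proposition \ref{coercive}. It follows that
\begin{equation}\label{bound}
\int_{U'}\|f_\ep\|_0^2\,\frac{dx}{r_\ep}\le\frac{C}{\min_{\supp\chi}r_\ep}\le C\ep^{-3}e^{15a/(4\ep)} .
\end{equation}

Let $v$ solve $Q_2v=0$ in $U$, and put $c_\ep(x):=\la f_\ep(x),1\ra$. Since $v$ is $C^1$, we have $|\cT v-c_\ep v|\le C_vr_\ep\|f_\ep\|_0$ on $U'$. On $U'$ we also have $r_\ep^3\le\ep^9e^{-63a/(8\ep)}$. By (\ref{bound}),
\begin{equation}\label{limit}
\|\cT v-c_\ep v\|_{U'}^2\le C_v\,e^{-33a/(8\ep)}\longrightarrow0\qquad(\ep\to0).
\end{equation}

Let $v_0,\dots,v_3$ be the solutions in $U$ with boundary values $1,x_1,x_2,x_3$. For small $\beta$ they are close to these four functions in $C^1(\overline{U'})$. So $v_0$ does not vanish on $\overline{U'}$, and the four vectors $(v_i,\nabla v_i)$ are linearly independent at every point of it. Put $\tilde c:=\cT v_0/v_0$. By (\ref{T}), $\tilde c=c$ on $O\cap U'$. By (\ref{limit}), $c_\ep\to\tilde c$ in $L^2(U')$, and so $\cT v_i=\tilde cv_i$ for all $i$. The first-order operator $v\mapsto Q_1(\tilde cv)-\tilde c\,Q_2v$ therefore annihilates $v_0,\dots,v_3$. Hence its coefficients vanish almost everywhere in $U'$. \bull

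\section{Determination of the Obstacle, the Magnetic Field and the Electric Potential}

\begin{theorem}\label{main}{\bf (Uniqueness at a Fixed Energy)}
Let $(K_j,A_j,V_j)$, $j=1,2$, satisfy Assumption \ref{ass}, with $A_1=A_2$ and $V_1=V_2$ outside some ball. Let $E>0$. Then $S_1(E)=S_2(E)$ if and only if $K_1=K_2$, $V_1=V_2$ almost everywhere, and there is a $c\in C^1(\Lambda_1)$, equal to one near infinity, such that
\begin{equation}\label{c}
|c|=1,\qquad\nabla c=i(A_1-A_2)\,c .
\end{equation}
In that case $B_1=B_2$ and $S_1=S_2$.
\end{theorem}

\pf Suppose that the stated conditions hold. Then $H_1=cH_2\bar c$. Taking $J$ supported where $c=1$, we see from (\ref{S}) that all the scattering matrices agree. By (\ref{c}), $A_1-A_2$ is locally a gradient, so $B_1=B_2$.

Conversely, let $S_1(E)=S_2(E)$. Take $\Omega_\infty$ as in Proposition \ref{green}, fix a ball $O_0$ with $\overline{O_0}\subset\Omega_\infty$, and put $u_j^f:=R_j^+f$ for $f\in C_0^\infty(O_0)$. We note that
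\begin{equation}\label{nonzero}
\text{for each}\ x\in\Lambda_j\ \text{there is an}\ f\ \text{with}\ u_j^f(x)\ne0 .
\end{equation}
Otherwise $G_j(x,\cdot)$ would vanish on $O_0$, and hence on the connected set $\Lambda_j\setminus(\Sigma_j\cup\{x\})$, contrary to (\ref{delta}). Let $\Lambda_*$ be the unbounded component of $\Lambda_1\cap\Lambda_2$, and let $\Sigma:=\Sigma_1\cup\Sigma_2$.

Step 1. The fields. Call a point of $\Lambda_*\setminus\Sigma$ \emph{good} if, in a neighborhood of it, $V_1=V_2$ and there is a $C^1$ function $c$ that satisfies (\ref{c}) and
\begin{equation}\label{match}
u_1^f=c\,u_2^f\quad\text{for all}\ f\in C_0^\infty(O_0).
\end{equation}
By (\ref{nonzero}), $c$ is unique, so it is a single-valued function on the open set of good points. By Proposition \ref{green}, the points of $\Omega_\infty$ are good, with $c=1$. Let $W$ be the component of the set of good points that contains $\Omega_\infty$. On $W$ we have $H_1c=cH_2$, and
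\begin{equation}\label{GG}
G_1(x,y)\,c(y)=c(x)\,G_2(x,y),\qquad x,y\in W,\ x\ne y .
\end{equation}
Indeed, for $y\in O_0$ this is (\ref{match}), and as functions of $y$ both sides solve the transpose of the equation $(H_2-E)u=0$ in the connected set $W\setminus\{x\}$.

Suppose that $W\ne\Lambda_*\setminus\Sigma$. The latter set is connected, so it contains a point of $\partial W$. Choose a point of $W$ very close to that point, and take the largest ball about it that lies in $W$. This ball touches $\partial W$ at some $x_0\in\Lambda_*\setminus\Sigma$. Let $U$ be a ball about $x_0$ with $\overline U\subset\Lambda_*\setminus(\Sigma\cup\overline{O_0})$, and let $O\subset U\cap W$ be a ball with $x_0\in\partial O$. By (\ref{GG}) we can define, for $x\neq y$,
$$
\Gamma_0(x,y):=\begin{cases}c(x)\,G_2(x,y),&(x,y)\in O\times U,\\ G_1(x,y)\,c(y),&(x,y)\in U\times O.\end{cases}
$$
Take $\vartheta_j$ and $Q_j$ from Lemma \ref{gauge}. Then $\Gamma:=-e^{-i\vartheta_1(x)}\Gamma_0(x,y)e^{i\vartheta_2(y)}$ is a bisolution. By (\ref{delta}) it satisfies (\ref{pole}), with $e^{-i\vartheta_1}ce^{i\vartheta_2}$ in place of $c$.

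We apply Theorem \ref{local} and return to the original gauges. We obtain a $C^1$ function $\tilde c$ on a connected neighborhood $U'$ of $x_0$, equal to $c$ on an open subset, such that $H_1\tilde c=\tilde cH_2$ in $U'$. Comparing the first-order terms in (\ref{Q}), we find $\nabla\tilde c=i(A_1-A_2)\tilde c$. Thus $|\tilde c|$ is constant, equal to one, and $(\mathbf p-A_1)^2\tilde c=\tilde c(\mathbf p-A_2)^2$. It follows that $V_1=V_2$ in $U'$. The function $u_1^f-\tilde cu_2^f$ solves $(H_1-E)u=0$ in $U'$ and vanishes on an open subset, so it vanishes in $U'$. Hence $x_0$ is good, which is impossible for a point of $\partial W$. We conclude that $W=\Lambda_*\setminus\Sigma$.

Step 2. The obstacle. By Step 1 and continuity, $|u_1^f|=|u_2^f|$ in $\Lambda_*$. Suppose that there is an $x_*\in\partial\Lambda_*\cap\Lambda_1$. Then $x_*\in K_2$. By (\ref{nonzero}) there are an $f$ and a ball $U\subset\Lambda_1$ about $x_*$ on which $|u_1^f|\ge c_0>0$.

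The set $\Lambda_*\cap U$ is a union of components of $\Lambda_2\cap U$, and $u_2^f$ is locally an $\cH^1$ limit of functions in $C_0^\infty(\Lambda_2)$. So the function $u$ that equals $u_2^f$ on $\Lambda_*\cap U$ and zero on the rest of $U$ belongs to $\cH^1(U)$. Then $\min(|u|,c_0)\in\cH^1(U)$ takes only the values $0$ and $c_0$, and so it is constant. But it equals $c_0$ on $\Lambda_*\cap U$ and zero on the interior of $K_2\cap U$, and both sets are open and nonempty. This contradiction shows that $\Lambda_*$ is closed in $\Lambda_1$. Hence $\Lambda_*=\Lambda_1$, and by symmetry $\Lambda_*=\Lambda_2$.

Step 3. The singular set. Near a point of $\Sigma\cap\Lambda_1$ we choose $f$ by (\ref{nonzero}) and extend $c$ as $u_1^f/u_2^f$. The extension is continuous, belongs to $\cH^1_{\rm loc}$, and satisfies (\ref{c}) almost everywhere. So its gradient is continuous, and $c\in C^1(\Lambda_1)$. \bull

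We now turn to the setting of \cite{bw}. By Assumptions 2.1 and 5.1 of that paper, the components of $K$ are smooth handlebodies. The field $B$ is bounded, divergence free and continuous near $\partial K$, and it has zero flux through the boundary of each component. Both $B$ and $\curl B$ are bounded and $O(|x|^{-2-\ep})$ for some $\ep>0$, and $V$ is a $\Delta$-bounded short-range potential. We use the following results of \cite{bw}.

\noindent (c) For any prescribed fluxes there is a Coulomb potential $A_C$ with $\curl A_C=B$. It is continuous on $\overline\Lambda$, divergence free and short-range, that is, $O(|x|^{-\mu})$ for some $\mu>1$ (Theorem 3.7). Short-range potentials, continuous on $\overline\Lambda$, with the same $B$ and the same fluxes modulo $2\pi$ give the same $S$ (equation (5.11)).

\noindent (d) Put $\phi_{\mathbf v}:=e^{i\mathbf v\cdot x/2}\phi$. If $\phi,\psi\in C_0^\infty$ are supported on lines that are parallel to $\mathbf v$ and miss $K$, then $(S\phi_{\mathbf v},\psi_{\mathbf v})=s_0+s_1/|\mathbf v|+o(1/|\mathbf v|)$ as $|\mathbf v|\to\infty$ in a fixed direction (Theorems 5.7 and 5.9). The coefficients $s_0,s_1$ for the lines that miss a closed ball containing $K$ determine $B$ and $V$ outside that ball, by Radon inversion on planes that miss the ball (proof of Theorem 6.3, and Remark 6.4).

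\begin{theorem}\label{main2}{\bf (High Velocities and One Energy)}
Let $(K_j,B_j,V_j)$, $j=1,2$, satisfy Assumptions 2.1 and 5.1 of \cite{bw}, with short-range magnetic potentials $A_j$, continuous on $\overline{\Lambda_j}$, and arbitrary fluxes. Suppose also that $V_j$ satisfies item 3 of Assumption \ref{ass} and is $O(|x|^{-\mu})$ for some $\mu>1$. Let $K_1\cup K_2\subset B_\rho$. Assume the following.
\begin{enumerate}
\item For every direction, and all $\phi,\psi\in C_0^\infty$ supported on lines in that direction that miss $\overline B_\rho$, we have $|\mathbf v|\,\big((S_1-S_2)\phi_{\mathbf v},\psi_{\mathbf v}\big)\to0$ as $|\mathbf v|\to\infty$ in that direction.
\item $S_1(E)=S_2(E)$ for one $E>0$.
\end{enumerate}
Then $K_1=K_2$, and $B_1=B_2$ and $V_1=V_2$ almost everywhere in $\Lambda_1$. Moreover, (\ref{c}) has a solution $c\in C^1(\Lambda_1)$. In particular, all of this holds if $S_1=S_2$.
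\end{theorem}

\pf Handlebodies have no second cohomology, so $\Lambda_j$ is connected by Alexander duality. By (c) we may replace $A_j$ by the Coulomb potential with the same fluxes. This changes $A_j$ by a gradient, and Assumption \ref{ass} now holds. By item 1 and (d), $B_1=B_2$ and $V_1=V_2$ for $|x|>\rho$. In this simply connected region $A_1-A_2=\nabla\vartheta$ with $\vartheta$ harmonic. Let $\chi$ be smooth, supported in $\{|x|>\rho\}$, and equal to one near infinity. By (c), replacing $A_2$ by $A_2+\nabla(\chi\vartheta)$ does not change $S_2$. The two configurations now agree outside a ball, and Theorem \ref{main} applies. \bull

Step 1 of the proof of Theorem \ref{main} also applies to boundary measurements.

\begin{corollary}\label{cald}
Let $\Omega\subset\R^3$ be a bounded connected domain with smooth boundary, and let $\Upsilon\subset\partial\Omega$ be open and nonempty. Let $V_1,V_2\in L^\infty(\Omega)$ be real, and suppose that zero is not a Dirichlet eigenvalue of $-\Delta+V_j$. If the two Dirichlet-to-Neumann forms agree on data supported in $\Upsilon$, then $V_1=V_2$.
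\end{corollary}

\pf Push the boundary outward over a small disc compactly contained in $\Upsilon$. This gives a smooth domain $\tilde\Omega$ with a connected open cap $\tilde\Omega\setminus\overline\Omega$. Extend both potentials to the cap by the constant $i$. The Dirichlet problems in $\tilde\Omega$ are uniquely solvable: taking imaginary parts shows that a null solution vanishes in the cap, and then it vanishes everywhere.

Let $u_j^f$ be the solutions with a source $f$ in the cap. Replace $u_2^f$ in $\Omega$ by the solution for $V_1$ with the same trace, which is supported in $\Upsilon$. By hypothesis, the resulting function is a weak solution for $V_1$ in $\tilde\Omega$, so it is $u_1^f$. Thus $u_1^f=u_2^f$ in the cap. Now (\ref{nonzero}) and Step 1 apply with $A_j=0$, with $\tilde\Omega$ in place of $\Lambda_*$, and with the cap in place of $\Omega_\infty$. They do not use that the $V_j$ are real. \bull

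\section{The Aharonov-Bohm Effect}

The flux through a closed curve in $\Lambda$ is the circulation of $A$ along it. In the next theorem neither $B$ nor $V$ has to vanish or to be known near the obstacle.

\begin{theorem}\label{flux}
Suppose that the hypotheses of Theorem \ref{main2} hold, or that those of Theorem \ref{main} hold and $S_1(E)=S_2(E)$. Then, for every closed piecewise $C^1$ curve $\sigma$ in $\Lambda_1=\Lambda_2$,
\begin{equation}\label{fl}
\int_\sigma A_1-\int_\sigma A_2\in2\pi\mathbb Z .
\end{equation}
Consequently, two configurations in the class of Theorem \ref{main2} have the same scattering operator if and only if they have the same obstacle, the same magnetic field, the same electric potential and the same fluxes modulo $2\pi$.
\end{theorem}

\pf Along $\sigma$, equation (\ref{c}) gives $c(\sigma(1))=c(\sigma(0))\exp\big(i\int_\sigma(A_1-A_2)\big)$. Since $c$ is single-valued and does not vanish, (\ref{fl}) follows. The last statement follows from Theorem \ref{main2}, (\ref{fl}) and (c). \bull

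In the notation of \cite[Remark 7.3]{bw}, the fluxes are now determined for all integral homology classes of $\Lambda$, and not only for those in the subspace $H_{1,\rm rec}$ generated by pairs of lines.

\begin{example}\label{example}{\rm
Place a solid torus, knotted or not, in $B_{1/2}$. Surround it by the shell $\{1\le|x|\le2\}$, through which one thin radial channel has been drilled, with rounded edges. The drilled shell is diffeomorphic to a ball, so the union $K$ of the two bodies is an obstacle of the kind considered in \cite{bw}. Take $B=0$ and let $V$ be bounded with compact support.

A line through $B_{1/2}$ crosses the sphere $|x|=3/2$ at two points more than $2$ apart, and these cannot both lie in the channel. So every line in $\Lambda$ misses $B_{1/2}$, and no closed curve of \cite[Theorem 7.1]{bw} links the torus. Neither the flux in the torus nor the values of $V$ in $B_{1/2}$ enter the coefficients $s_0,s_1$ of (d).

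On the other hand, $A$ is a gradient outside a ball, so we can choose a gauge in which it has compact support. By Theorems \ref{main} and \ref{flux}, among configurations with compactly supported potentials the scattering matrix at any one energy determines the shell, the torus, the potential $V$ in all of $\Lambda$, and the flux in the torus modulo $2\pi$.
}\end{example}

\section{Appendix A}

Here we prove Proposition \ref{coercive}. The positive term comes from a Weitzenb\"ock identity of the kind used in tensor tomography \cite{psu}. The idea of using such a comparison on moving spheres is from \cite{o1}.

\noindent Step 1. Algebra. Identify the spherical harmonics of degree $k$ with the homogeneous harmonic polynomials in $z$, and give them the norm $|p|^2:=(2k+1)\|p\|_0^2$. Then $D_j=\partial/\partial z_j$. By the divergence theorem its adjoint in this norm is, on degree $k$,
$$D_j^+=(2k+1)z_j-|z|^2\,\partial/\partial z_j .$$
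This is $2k+1$ times the harmonic projection of multiplication by $z_j$, and its norm is $O(k+1)$. Put $M_{ij}:=z_iD_j-z_jD_i$. Direct computation gives
\begin{equation}\label{alg}
\begin{gathered}
D_j^t(2N+1)=(2N+1)D_j^+,\qquad\sum_j(D_j^+)^2=0,\qquad\sum_jD_j^+M_{ji}=-D_i^+N,\\
[D_i,D_j^+]=(2N+1)\delta_{ij}-2M_{ij},\qquad D_j^+D_i-D_i^+D_j=-(2N-1)M_{ij}.
\end{gathered}
\end{equation}

Suppose first that $u$ is smooth and has finitely many degrees, and write $u=(2N+1)^{3/2}p$, $p=\sum p_k$. From now on $\partial_j=\partial/\partial x_j$. We have $(\partial_j-\gamma_jN)\,r^{-1}D_j^+=r^{-1}D_j^+(\partial_j-\gamma_jN)$. So (\ref{L}) and (\ref{alg}) give $r^2Lu=(2N+1)^{3/2}\mathcal Lp$, where
$$
\mathcal L:=Y+2X\varrho,\quad Y:=r^2\sum_j(\partial_j-\gamma_jN)^2,\quad X:=r\sum_jD_j^+(\partial_j-\gamma_jN),\quad\varrho:=\Big(\frac{2N+1}{2N+3}\Big)^{1/2}.
$$
Norms and adjoints now refer to $\|p\|^2:=\sum_k\int|p_k|^2r^{-3}dx$. Then $\|\mathcal Lp\|^2=\int\|rLu\|_{-1}^2\,dx/r$.

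\noindent Step 2. The positive term. The measure $r^{-3}dx$ is the volume of the metric $e^{2w}dx^2$. In the orthonormal frame $r\partial_j$, the Levi-Civita connection of this metric acts on harmonic polynomials by $\nabla_j=r(\partial_j+\sum_i\gamma_iM_{ji})$. By (\ref{alg}), $X=\sum D_j^+\nabla_j$. The families $D_j$ and $D_j^+$ define parallel tensors, since they are equivariant under rotations. Writing $\nabla^2_{ij}$ for second covariant derivatives, we therefore have
$$X^*X=-\sum_{i,j}D_iD_j^+\nabla_{ij}^2,\qquad XX^*=-\sum_{i,j}D_j^+D_i\nabla^2_{ji}.$$
With the curvature $\Omega_{ij}:=\nabla^2_{ij}-\nabla^2_{ji}$, the second line of (\ref{alg}) gives
$$
X^*X-XX^*=(2N+1)\Big(\nabla^*\nabla+\sum_{i<j}M_{ij}\Omega_{ij}\Big).
$$
At a given point choose a frame that diagonalizes the Ricci tensor. In dimension three we then have $\Omega_{ij}=\kappa_{ij}M_{ij}$, where the $\kappa_{ij}$ are sectional curvatures. The sectional curvature of the plane with Euclidean unit normal $e$ is
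$$-r^2\big(\tr(w''|_{e^\perp})+(\gamma\cdot e)^2\big)\le-4r^2,$$
by (\ref{r}). The $M_{ij}$ are skew-adjoint, and $\sum_{i<j}|M_{ij}p_k|^2=k(k+1)|p_k|^2$. Hence
\begin{equation}\label{weitz}
\|Xp_k\|^2-\|X^*p_k\|^2\ge(2k+1)\big(\|\nabla p_k\|^2+4k(k+1)\|rp_k\|^2\big).
\end{equation}
For $k=0$ we also have $\|\nabla p_0\|^2\ge6\|rp_0\|^2$, because
$$0\le\int|\partial p_0+\gamma p_0|^2e^wdx=\int\big(|\partial p_0|^2-(\Delta w)|p_0|^2\big)e^wdx .$$
The values $\varrho_k$ of $\varrho$ increase with $k$, and $\varrho_k^2\ge1/3$. Also, $X^*p_0=0$. So (\ref{weitz}) gives, with an absolute constant $c_1>0$,
\begin{equation}\label{pos}
\|X\varrho p\|^2-\|\varrho X^*p\|^2\ge\sum_k\varrho_k^2\big(\|Xp_k\|^2-\|X^*p_k\|^2\big)\ge c_1\mathcal E,
\end{equation}
where
$$\mathcal E:=\sum_k\big((k+1)\|\nabla p_k\|^2+(k+1)^3\|rp_k\|^2\big).$$

\noindent Step 3. The remaining terms. Since $Y^*$ commutes with $\varrho$,
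\begin{equation}\label{comm}
\|\mathcal Lp\|^2-\|\mathcal L^*p\|^2=4\big(\|X\varrho p\|^2-\|\varrho X^*p\|^2\big)+4\,{\rm Re}\,([Y^*,X]\varrho p,p)+([Y^*,Y]p,p).
\end{equation}
On degree $k$ we have $Y^*=r^2P_k$, where $P_k:=\sum_i(\partial_i+(k+1)\gamma_i)^2$. The operator $P_k$ commutes with each $\partial_j+(k+1)\gamma_j$. It follows that, on degree $k$,
\begin{align*}
[Y^*,X]&=r^3\sum_jD_j^+\big(2\gamma_jP_k-(2k+1)[P_k,\gamma_j]\big),\\
[Y^*,Y]&=[Y^*-Y,Y]=(2k+1)\big[\,r^2(2\gamma\cdot\partial+\Delta w+|\gamma|^2),\,Y\big].
\end{align*}
By (\ref{r}), both operators have the form $r^3\sum_{|\alpha|\le2}c_\alpha\partial^\alpha$, with
$$|c_\alpha|+\lambda^{-1}|\partial c_\alpha|\le C\big(\lambda(k+1)\big)^{3-|\alpha|}.$$
Each changes the degree by at most one. After one integration by parts in the terms with $|\alpha|=2$, the last two terms of (\ref{comm}) are bounded in absolute value by
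$$
C\sum_k\int\big(\lambda(k+1)|\partial p_k|^2+\lambda^3(k+1)^3|p_k|^2\big)dx\le C\delta\,\mathcal E .
$$
Here we used $r\lambda^3\le\delta$ and
\begin{equation}\label{der}
|\partial p_k|\le r^{-1}|\nabla p_k|+C\lambda k|p_k| .
\end{equation}
For small $\delta$, (\ref{pos}) and (\ref{comm}) give $\mathcal E\le C\|\mathcal Lp\|^2$. The left side of the estimate in Proposition \ref{coercive} equals
$$\sum_k\int\big((2k+1)^3|p_k|^2+(2k+1)r^2|\partial p_k|^2\big)\frac{dx}r,$$
which is at most $C\mathcal E$ by (\ref{der}). This proves the proposition for smooth $u$ with finitely many degrees.

\noindent Step 4. Approximation. Let $u$ be as in the proposition, with $\ep$ fixed. Take $\theta\in C_0^\infty(\R)$ equal to one on $[0,1]$, and put $u_n:=\theta(N/n)u$. The only part of $L$ that does not commute with $\theta(N/n)$ is $2r^{-1}\sum_jD_j^t(\partial_j-\gamma_jN)$. The numbers $(k+1)\big(\theta(k/n)-\theta((k+1)/n)\big)$ are uniformly bounded and vanish for $k<n$. Since $\partial u$ and $Nu$ belong to $L^2(U;\cH^{-1/2})$, we get $Lu_n\to Lu$ in $L^2(U;\cH^{-1})$. Each $u_n$ has finitely many degrees and $\Delta_xu_n\in L^2$, so $u_n$ is an $\cH^2$ limit in $x$ of smooth functions with compact support. The estimate therefore holds for $u_n$, and in the limit for $u$. \bull

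\end{document}
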